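\documentclass{amsart}

\usepackage{amsthm}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{fullpage}

\title{CAT(0) Groups with Exactly $n$ Boundaries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{prop}{Proposition}[section]
\newtheorem{fact}[prop]{Fact}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{definition}[prop]{Definition}

\newtheorem*{Thm1}{Theorem 1}
\newtheorem*{Thm2}{Theorem 2}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem*{claim}{Claim}

\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\tw}{tw}
\DeclareMathOperator{\diam}{diam}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\begin{abstract}
Croke and Kleiner showed that the visual boundary of a CAT(0) group need not be unique, and Wilson and Mooney found groups with uncountably many boundaries. We prove that every finite number occurs as well: for each positive integer $n$ there is a CAT(0) group with exactly $n$ boundaries up to homeomorphism. The number of boundaries is not a commensurability invariant, and a group with a unique boundary can have a finite index subgroup with several.
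\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A geodesic metric space $X$ is CAT(0) if its triangles are at least as thin as their Euclidean comparison triangles; our reference for the subject is Bridson and Haefliger \cite{BH}. When $X$ is proper, the asymptote classes of geodesic rays form the \textit{visual boundary} $\partial X$, and $\overline X=X\cup\partial X$ is compact and metrizable in the cone topology. If a group $G$ acts on $X$ geometrically (properly, cocompactly and by isometries), we say that $X$ is a \textit{CAT(0) $G$--space} and that $\partial X$ is a \textit{boundary} of $G$. Boundaries are counted up to homeomorphism, and $G$ is \textit{rigid} when the count is one.

Hyperbolic CAT(0) groups are rigid. So are their products with free abelian groups, by Bowers and Ruane \cite{BR}, and their products with each other, by Ruane \cite{Ru}. Further rigid groups include the groups with isolated flats, by Hruska and Kleiner \cite{HK}, and the uniform lattices in products of trees, by Jankiewicz, Karrer, Ruane and Sathaye \cite{JKRS}.

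The first non-rigid group was found by Croke and Kleiner \cite{CK}, and Wilson \cite{Wi} showed that it has uncountably many boundaries. Mooney \cite{Mo1} reached the same conclusion for the group of a connected sum of two non-trivial torus knots. More non-rigid groups appear in work of Mooney \cite{Mo2} and of Ben-Zvi and Kropholler \cite{BK}. These papers give lower bounds for the number of boundaries, and they all exploit an angle which can be varied continuously. One might therefore expect a dichotomy: a CAT(0) group is either rigid or has uncountably many boundaries. As far as we know, no non-rigid group has been shown to have fewer.

In this article we show that the dichotomy fails for every finite value.

\begin{Thm1}
For every positive integer $n$ there is a one-ended, torsion-free CAT(0) group with exactly $n$ boundaries.
\end{Thm1}

The groups are fundamental groups of flat torus bundles over graphs with hyperbolic surfaces attached. Producing $n$ boundaries is a variation on the Croke--Kleiner argument. The main work is the upper bound, which concerns \textit{all} CAT(0) spaces on which the group acts geometrically. We attach an integer to each such action and prove that it is a complete invariant of the boundary.

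Guilbault and Mooney \cite{GM} remark that a group can have fewer boundaries than one of its finite index subgroups. Our examples show that even rigidity can be lost in this way.

\begin{Thm2}
For every $r\ge2$ there are pairwise commensurable CAT(0) groups having exactly $1,2,\dots,r$ boundaries. In particular, rigidity is not a quasi-isometry invariant, and a rigid group can have a non-rigid subgroup of finite index.
\end{Thm2}

We do not know whether a CAT(0) group can have a countably infinite number of boundaries.

\section{Watermarks and Twisting}
\label{sec:plan}

We first recall how boundaries are told apart in \cite{CK,Wi,Mo1}. The spaces there are covered by convex \textit{blocks}, and the boundary of a block is the suspension of a Cantor set. The suspension points of the neighboring blocks mark a subset of it. The closure of this subset meets every suspension arc in the same pattern, called a \textit{watermark} in \cite{Mo2}. Croke and Kleiner distinguish a watermark with one point from a watermark with two. Since each mark is itself a suspension point of another block, marks give rise to further marks, and Wilson recovers the angle by iterating.

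We keep the watermark but prevent the iteration, by attaching hyperbolic surfaces to the blocks. The marks are moved by letting a free group translate in a Euclidean factor, which is the twisting introduced by Bowers and Ruane \cite{BR}.

Fix integers $r\ge2$ and $1\le n\le r$. Let $F$ be the free group on $a_1,\dots,a_r$, let $z_1,\dots,z_r$ be the standard basis of $\Z^r$, and define $\rho:F\to GL_r(\Z)$ by
\[
 \rho(a_i)z_j=\begin{cases} z_j&\text{if } i=j<n,\\ -z_j&\text{otherwise.}\end{cases}
\]
Put $P=\Z^r\rtimes_\rho F$. For $1\le i\le r$ let $H_i$ be the free group on $b_i,c_i$, viewed as the fundamental group of a one-holed torus.

\begin{definition}
The group $G=G_{r,n}$ is obtained from $P*H_1*\dots*H_r$ by imposing the relations $a_i=[b_i,c_i]$. Given a CAT(0) $G$--space $X$, an index $i$ is \textit{twisted} if $i<n$ and the elements $a_iz_i$ and $a_iz_i^{-1}$ have different translation lengths on $X$. The \textit{twist number} $\tw(X)$ is the number of twisted indices.
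\end{definition}

Thus $0\le\tw(X)\le n-1$. We prove three statements about CAT(0) $G$--spaces $X$ and $X'$.

\begin{ThmA}
Each of $0,1,\dots,n-1$ is the twist number of some CAT(0) $G$--space.
\end{ThmA}

\begin{ThmB}
If $\partial X$ and $\partial X'$ are homeomorphic, then $\tw(X)=\tw(X')$.
\end{ThmB}

\begin{ThmC}
If $\tw(X)=\tw(X')$, then $\partial X$ and $\partial X'$ are homeomorphic.
\end{ThmC}

The homeomorphism in Theorem C is built one piece at a time along a Bass--Serre tree, much as Behrstock and Neumann \cite{BN} build quasi-isometries between graph manifolds. The difficulty is that the parts of $\partial X$ attached to a block do not form a null sequence. They come in families indexed by $\Z^r$ and accumulate on arcs, so they cannot be matched arbitrarily. We first rearrange the boundary of $F$ so that distances to the attaching lines are multiplied by an asymptotically constant factor. We then match the families by a volume preserving linear map. The direction $z_r$, which is never twisted, supplies the freedom needed to preserve volume.

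\section{Branch Structures on CAT(0) Spaces}
\label{sec:branches}

Let $X$ be a CAT(0) $G$--space with basepoint $o$. We write $N_R(\cdot)$ for closed neighborhoods, and fix $R$ with $X=N_R(Go)$. The \textit{limit set} of a subset of $X$ is the intersection of its closure with $\partial X$. Diameters in $\partial X$ refer to a fixed metric on $\overline X$. The following is immediate from the convexity of the metric on $X$.

\begin{fact}
\label{fact:shadow}
Suppose that the points $p_k\in X$ leave every compact set, and that the rays from $o$ to $\xi_k\in\partial X$ pass within a fixed distance of $p_k$. Then $p_k\to\xi$ if and only if $\xi_k\to\xi$.
\end{fact}

Let $T$ be the Bass--Serre tree of the splitting which defines $G$. Its vertices are the cosets $gP$, called \textit{block vertices}, and the cosets $gH_i$, called \textit{surface vertices}. The coset $g\langle a_i\rangle$ is an edge of \textit{type} $i$ joining $gP$ to $gH_i$. For a vertex or edge $s$, let $X_s=s\cdot o$ and let $Z_s$ be its limit set.

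Choose an axis $A_i$ of $a_i$, oriented in the direction of translation. For $e=g\langle a_i\rangle$ put $A_e=gA_i$. This oriented line is uniformly Hausdorff close to $X_e$, and $Z_e$ consists of its endpoints $e^-$ and $e^+$. A compact set meets $A_e$ for only finitely many $e$.

Now give $e$ a direction in $T$, and write $\bar e$ for its reversal. This has no effect on $A_e$ or $e^\pm$. Let $X^e$ be the union of the sets $X_v$ over the vertices $v$ lying on the same side of $e$ as its terminal vertex. The \textit{branch} $B_e$ is the limit set of $X^e$.

\begin{lemma}
\label{le:separate}
There is a constant $K$ such that, for every $e$, every path from $N_R(X^e)$ to $N_R(X^{\bar e})$ meets $N_K(A_e)$.
\end{lemma}

\begin{proof}
Generate $G$ by finite generating sets of $P$ and the $H_i$. Adjacent elements of the Cayley graph then belong to a common vertex of $T$. So a path in the Cayley graph from one side of $e$ to the other contains an element $g$ which belongs to vertices on both sides. The vertices containing $g$ are $gP,gH_1,\dots,gH_r$, and they span a subtree all of whose edges contain $g$. Hence $g\in e$. The lemma follows because the orbit map $G\to X$ is a quasi-isometry.
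\end{proof}

Part (4) of the next lemma is a coarse form of the Convex Splitting Theorem of Hruska and Ruane \cite{HR}.

\begin{lemma}
\label{le:branches}
Let $e$ be a directed edge and $v$ a vertex.
\begin{enumerate}
\item $B_e\cup B_{\bar e}=\partial X$ and $B_e\cap B_{\bar e}=Z_e$.
\item Every ray from a point of $X^{\bar e}$ to a point of $B_e-Z_e$ meets $N_K(A_e)$.
\item $\partial X$ is the disjoint union of $Z_v$ and the open sets $B_f-Z_f$, where $f$ ranges over the edges with initial vertex $v$.
\item Geodesics between points of $X_v$ lie in a uniform neighborhood of $X_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $c$ be a ray to a point $\xi\in B_e-Z_e$. The function $d(c(t),A_e)$ is convex and unbounded, so for all large $t$ it exceeds both $K$ and $d(c(0),A_e)$. Fix such a $t$. Choose $x_k\in X^e$ converging to $\xi$, and let $c_k$ be the geodesic from $c(0)$ to $x_k$. For large $k$ the same inequalities hold at $c_k(t)$, so by convexity $c_k$ misses $N_K(A_e)$ from time $t$ on. By Lemma \ref{le:separate}, $c_k(t)\notin N_R(X^{\bar e})$. Hence $c_k(t)$, and in the limit $c(t)$, lies in $N_R(X^e)$.

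Thus $c$ eventually stays in $N_R(X^e)-N_K(A_e)$. This gives (2). It also shows that $\xi\notin B_{\bar e}$, since $N_R(X^e)\cap N_R(X^{\bar e})\subset N_K(A_e)$. The rest of (1) is clear.

For (3), let $c$ be a ray from a point of $X_v$ to $\xi\notin Z_v$. It leaves every bounded neighborhood of $X_v$. So at some time $t$ it lies in $N_R(X^f)-N_K(A_f)$ for an edge $f$ with initial vertex $v$. By Lemma \ref{le:separate} it met $N_K(A_f)$ earlier, so by convexity it never does so again. It therefore stays in $N_R(X^f)$, and $\xi\in B_f-Z_f$. Disjointness follows from (1), because $Z_v$ and all the other branches at $v$ lie in $B_{\bar f}$.

For (4), a point of such a geodesic lies in $N_R(X_v)$ or in $N_R(X^f)$ for some $f$ with initial vertex $v$. In the second case the geodesic meets $N_K(A_f)$ on both sides of the point. So the point lies in the convex set $N_K(A_f)$, which is uniformly close to $X_f\subset X_v$.
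\end{proof}

\section{Blocks and Surfaces}
\label{sec:pieces}

\subsection{Blocks}
\label{sec:blocks}
By the Flat Torus Theorem \cite[Theorem II.7.1]{BH}, the closed convex set $\Min(\Z^r)$ splits as $Y\times E$ with $E$ a Euclidean space of dimension $r$. The group $P$ preserves this splitting, while $\Z^r$ acts trivially on $Y$ and as a lattice of translations on $E$. It follows that $F=P/\Z^r$ acts properly on $Y$. We identify $E$ with $\R^r$, carrying some inner product, so that $\Z^r$ acts in the standard way. Then $P$ acts on $E$ by affine maps with linear part $\rho$. We take $o=(o_Y,0)\in Y\times E$ and write $|y|=d(o_Y,y)$.

\begin{lemma}
$F$ acts geometrically on $Y$, and $Z_P=\partial(Y\times E)$.
\end{lemma}

\begin{proof}
We must show that $Y\times E$ lies in a bounded neighborhood of $X_P$. Let $x\in Y\times E$ lie in $N_R(X^e)$, where $e$ has initial vertex $P$. Since $z_1e\ne e$, we have $z_1x\in N_R(X^{\bar e})$, so $[x,z_1x]$ meets $N_K(A_e)$. The length of this segment is the translation length of $z_1$, which does not depend on $x$.
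\end{proof}

In particular $Y$ is Gromov hyperbolic, and $\partial Y$ is the Cantor set $\partial F$. The \textit{block boundary} $Z_P$ is the join $\partial Y*\partial E$. As in \cite{GM} we describe it by slopes:
\[
 Z_P=(\partial F\times E)\sqcup\partial E .
\]
Here $(\eta,s)$ is the endpoint of the ray $t\mapsto(\gamma(t),ts)$, where $\gamma$ is the unit speed ray from $o_Y$ to $\eta$. The sets $\{\eta\}\times E$ are the \textit{longitudes}, and the points of the sphere $\partial E$ are the \textit{poles}.

\begin{fact}
\label{fact:slopes}
A sequence $(y_k,u_k)$ in $Y\times E$ converges to $(\eta,s)$ if and only if $y_k\to\eta$ and $u_k/|y_k|\to s$. It converges to a pole $\theta$ if and only if $u_k/(1+|y_k|)\to\theta$ in $\overline E$.
\end{fact}

Since $Y\times E$ is closed, convex and $P$--invariant, we may choose the axes $A_i$ inside it. As $a_i$ fixes no point of $Y$, we can write
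\[
 A_i(t)=(\gamma_i(t),\,u_i+t\alpha_i),
\]
where $\gamma_i$ is a unit speed axis of $a_i$ in $Y$. We call $\alpha_i\in E$ the \textit{slope} of $a_i$.

\begin{lemma}
\label{le:slopes}
The slope $\alpha_i$ is a multiple of $z_i$, and it is nonzero if and only if $i$ is twisted. In particular $\alpha_r=0$.
\end{lemma}

\begin{proof}
Since $a_i$ translates $A_i$, the map $\rho(a_i)$ fixes $\alpha_i$. Hence $\alpha_i=0$ for $i\ge n$, and $\alpha_i\in\R z_i$ for $i<n$. In the second case $a_i$ and $z_i$ act on the flat plane $\gamma_i\times(u_i+\R z_i)$ by translations. The translations $a_iz_i$ and $a_iz_i^{-1}$ have equal length exactly when $a_i$ and $z_i$ are orthogonal, that is, when $\alpha_i=0$.
\end{proof}

By a \textit{line} of type $i$ we mean a coset $\ell=g\langle a_i\rangle$ in $F$. It has endpoints $\ell^\pm=ga_i^{\pm\infty}\in\partial F$ and a shortest element $g_\ell$. The \textit{color} of $\ell$ is its type $i$ together with, when $i<n$, the sign in the equation $\rho(g)z_i=\pm z_i$. This sign records the parity of the number of letters of $g$ other than $a_i^{\pm1}$. So we can control it by appending letters.

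\begin{fact}
\label{fact:colors}
Given a color, every nontrivial reduced word can be extended by at most two letters to the shortest element of a line of that color.
\end{fact}

Let $\gamma_\ell=g\gamma_i$, parametrized so that $\gamma_\ell(0)$ is its closest point to $o_Y$, and let $D(\ell)=|\gamma_\ell(0)|$. Since $Y$ is hyperbolic,
\begin{equation}
\label{eq:depth}
 |\gamma_\ell(t)|=D(\ell)+|t|+O(1)
\end{equation}
uniformly in $\ell$ and $t$. Put $\alpha_\ell=\rho(g)\alpha_i$, which depends only on the color of $\ell$. The edges of $T$ at the vertex $P$ are the cosets $zg\langle a_i\rangle$ with $z\in\Z^r$ and $g\in F$. Their axes are therefore the geodesics
\begin{equation}
\label{eq:axes}
 A_{\ell,u}(t)=(\gamma_\ell(t),\,u+t\alpha_\ell),\qquad u\in u_\ell+\Z^r,
\end{equation}
where $\ell$ ranges over all lines and $u_\ell\in[0,1)^r$ is a suitable vector. The endpoints of $A_{\ell,u}$ are $(\ell^\pm,\pm\alpha_\ell)$.

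\subsection{Surfaces}
\label{sec:surfaces}
By Lemma \ref{le:branches}(4), a geodesic of $X$ between points of $H_io$ is followed at bounded distance by a sequence in $H_io$. By properness, consecutive terms can be taken at bounded word distance. So the orbit map of $H_i$ is a quasi-isometric embedding, and the sequence is a quasigeodesic in the Cayley tree of $H_i$. Hence such geodesics are uniformly Hausdorff close to the images of geodesics in the tree. The orbit map therefore extends to a homeomorphism $\partial H_i\to Z_{H_i}$.

A hyperbolic structure with geodesic boundary on the one-holed torus embeds $\partial H_i$ as a Cantor set in a circle. Thus for every surface vertex $w$, the set $Z_w$ is a cyclically ordered Cantor set. Its gaps correspond to the edges $f$ at $w$, and the gap corresponding to $f$ has endpoints $f^\pm$. In particular
\begin{equation}
\label{eq:disjoint}
 Z_e\cap Z_f=\emptyset\quad\text{for distinct edges $e,f$ at a surface vertex.}
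\end{equation}

Fix an edge $e$ at $w$. Removing its gap, we order $Z_w$ linearly from $e^-$ to $e^+$. The stabilizer of $w$ preserves the orientation of the circle and is transitive on gaps, so $f^+<f^-$ for every other edge $f$ at $w$. These other edges form a countable dense linear order without endpoints. Let $a$ be the generator of the stabilizer of $e$ which translates towards $e^+$. Given an edge $f_0\ne e$ at $w$, let
\[
 I=\{\xi\in Z_w\mid f_0^+\le\xi<af_0^+\}.
\]
The translates $a^kI$ partition $Z_w-Z_e$, and each $Z_f$ with $f\ne e$ lies in one of them.

\begin{lemma}
\label{le:gate}
There is a constant $K_1$ such that for each edge $e$ we can choose $f_0$ and a point $q\in A_e$ with the following property. For every $k\in\Z$, every geodesic from a point of $N_K(A_e)$ to a point of $a^kI$, or to a point of $N_K(A_f)$ with $Z_f\subset a^kI$, passes within $K_1$ of $a^kq$.
\end{lemma}

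\begin{proof}
After translating, we may assume that $e=\langle a_i\rangle$ and $k=0$. The closure of $I$ is disjoint from $Z_e$. So in the Cayley tree of $H_i$, all geodesics from the convex hull of $Z_e$ to the convex hull of $I$ meet a fixed ball about the identity. Each coset $f$ is uniformly close to the convex hull of $Z_f$. The statement for geodesic segments now follows from the comparison of geodesics above and the convexity of the metric on $X$. The statement for rays follows by taking limits.
\end{proof}

From now on we root $T$ at the vertex $P$ and direct edges away from the root unless we say otherwise. Thus $o\in X^{\bar e}$ for every $e$. A \textit{bead} is a branch $B_f$ where the initial vertex of $f$ is a surface vertex.

Let $e$ end at a surface vertex $w$. By Lemma \ref{le:branches}(3), $B_e-Z_e$ is the union of $Z_w-Z_e$ and the beads $B_f$ at $w$. If $\xi\in a^kI$, or if $\xi\in B_f$ with $Z_f\subset a^kI$, we call $a^kq\in A_e$ the \textit{foot} of $\xi$.

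\begin{corollary}
\label{co:feet}
\rule{0cm}{0cm}
\begin{enumerate}
\item The ray from $o$ to a point of $B_e-Z_e$ passes within $K_1$ of the foot of that point.
\item For every $\epsilon>0$, only finitely many beads have diameter greater than $\epsilon$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma \ref{le:branches}(2), the ray to $\xi\in B_e-Z_e$ meets $N_K(A_e)$. If $\xi\in B_f-Z_f$ for a bead $B_f$ at $w$, it also meets $N_K(A_f)$. So (1) follows from Lemma \ref{le:gate}.

Now apply Lemma \ref{le:gate} with $e$ and $f$ interchanged. It gives a point $q_f\in A_f$ such that every geodesic between $N_K(A_e)$ and $N_K(A_f)$ passes within $K_1$ of $q_f$. By taking limits, so does every ray from $N_K(A_e)$ to a point of $Z_f$. Hence all rays from $o$ to $B_f$ pass within $K_1$ of $q_f$. A compact set contains $q_f$ for only finitely many $f$, so (2) follows from Fact \ref{fact:shadow}.
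\end{proof}

It follows that for every infinite path $e_1,e_2,\dots$ from the root, the nested compact sets $B_{e_k}$ intersect in a single point. We call such points \textit{irrational}.

\begin{corollary}
\label{co:structure}
\rule{0cm}{0cm}
\begin{enumerate}
\item Distinct block boundaries are disjoint.
\item Distinct infinite paths from the root give distinct irrational points, and the irrational points are exactly the points which lie in no $Z_v$.
\item $B_e$ is the union of the sets $Z_v$ with $v$ beyond $e$ and the irrational points whose paths cross $e$.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that a geodesic in $T$, directed in any way, enters a surface vertex along $e$ and leaves along $f$. By Lemma \ref{le:branches}(1) and \eqref{eq:disjoint}, $B_{\bar e}\cap B_f\subset Z_e\cap Z_f=\emptyset$. This proves (1). It also separates irrational points from each other and from every $Z_v$. If a point lies in no $Z_v$, repeated use of Lemma \ref{le:branches}(3) produces an infinite path whose branches contain it. This proves (2), and (3) follows from (2) and Lemma \ref{le:branches}(1).
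\end{proof}

\begin{lemma}
\label{le:connected}
If $e$ ends at a surface vertex, then $B_e-Z_e$ is connected and has closure $B_e$. Moreover $\partial X$ is connected.
\end{lemma}

\begin{proof}
Let $w$ be the terminal vertex of $e$. Both points of $Z_e$ are limits of points of $Z_w-Z_e$, so the closure is $B_e$.

Suppose that a continuous function $\chi:B_e-Z_e\to\{0,1\}$ is constant on each bead at $w$. It then takes the same value at the two ends of each gap of $Z_w-Z_e$, so it extends continuously over an open interval. Hence $\chi$ is constant. It therefore suffices to show that beads are connected.

Suppose that $\chi$ is a continuous nonconstant $\{0,1\}$--valued function on a bead. By uniform continuity and Corollary \ref{co:feet}(2), it is nonconstant on only finitely many of the beads contained in this one. Among them choose $B_f$ with $f$ farthest from the root, and let $v$ be the terminal vertex of $f$. Then $B_f$ is the union of the connected set $Z_v$ and the branches $B_{e'}$, where $e'$ begins at $v$. By the previous paragraph $\chi$ is constant on each of these branches, and each of them meets $Z_v$. So $\chi$ is constant on $B_f$, a contradiction.

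Finally, $\partial X$ is the union of $Z_P$ and connected branches which meet it.
\end{proof}

\subsection{Model Spaces}

\begin{ThmA}
Each of $0,1,\dots,n-1$ is the twist number of some CAT(0) $G$--space.
\end{ThmA}

\begin{proof}
Let $0\le j\le n-1$. Put $s_i=1$ for $i\le j$ and $s_i=0$ otherwise. Let $Y_0$ be the Cayley tree of $F$, and let $P$ act on $Y_0\times\R^r$ by
\[
 z\cdot(y,u)=(y,u+z),\qquad a_i\cdot(y,u)=(a_iy,\ \rho(a_i)u+s_iz_i).
\]
This action is free and geometric, and its quotient is a nonpositively curved torus bundle over a rose. If $\gamma_i$ is the axis of $a_i$ in $Y_0$, then $t\mapsto(\gamma_i(t),ts_iz_i)$ is an axis of $a_i$. It descends to a simple closed geodesic lying over the $i$-th petal.

Along each of these $r$ geodesics, attach a hyperbolic one-holed torus whose boundary is a geodesic of the same length. The result is a compact nonpositively curved space \cite[Proposition II.11.6]{BH} with fundamental group $G$. Its universal cover contains $Y_0\times\R^r$ as a convex subspace. For $i<n$ the translation lengths of $a_iz_i^{\pm1}$ are $\sqrt{1+(s_i\pm1)^2}$, so the twist number is $j$.
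\end{proof}

\begin{prop}
\label{prop:commensurable}
The groups $G_{r,1},\dots,G_{r,r}$ have isomorphic subgroups of finite index.
\end{prop}

\begin{proof}
Let $\Gamma=H_1*\dots*H_r$, and embed $F$ in $\Gamma$ by $a_i\mapsto[b_i,c_i]$. Then $G=P*_F\Gamma$, and killing $\Z^r$ retracts $G$ onto $\Gamma$. Map $\Gamma$ onto a product of $r$ dihedral groups of order $8$, sending $H_i$ onto the $i$-th factor. Each $a_i$ goes to the central involution of its factor. Let $\Gamma_0$ be the kernel and let $G_0$ be its preimage in $G$.

The group $F_0=F\cap\Gamma_0$ is the kernel of $F\to(\Z/2)^r$, so it lies in $\ker\rho$. Hence $P\cap G_0=\Z^r\times F_0$. Consider the action of $G_0$ on the Bass--Serre tree of $P*_F\Gamma$. The quotient is a star with central group $\Gamma_0$ and one edge for each double coset $\Gamma_0gF$ in $\Gamma$. So $G_0$ is obtained from $\Gamma_0$ by amalgamating a copy of $\Z^r\times gF_0g^{-1}$ along $gF_0g^{-1}$ for each double coset. This description does not involve $n$.
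\end{proof}

\section{The Main Theorem}
\label{sec:main}

Throughout this section $X$ and $X'$ are CAT(0) $G$--spaces. Objects associated to $X'$ carry a prime.

\subsection{Reading the Watermark}

\begin{ThmB}
If $\partial X$ and $\partial X'$ are homeomorphic, then $\tw(X)=\tw(X')$.
\end{ThmB}

\begin{proof}
We first show that every embedded $r$--sphere $S\subset\partial X$ lies in a block boundary. Since $r\ge2$, no pair of points separates $S$. So if $S$ meets $B_e-Z_e$, then $S\subset B_e$ by Lemma \ref{le:branches}(1). Start at the root. As long as $S$ does not lie in $Z_v$ for the current vertex $v$, Lemma \ref{le:branches}(3) gives an edge $e$ leaving $v$ with $S\subset B_e$, and we move along it. We never backtrack, and we must stop by Corollary \ref{co:feet}(2). Thus $S\subset Z_v$ for some $v$. This is a block vertex, since otherwise $Z_v$ would be a Cantor set.

A block boundary is a union of $r$--spheres which all contain its poles, and distinct block boundaries are disjoint. So a homeomorphism $h:\partial X\to\partial X'$ carries each block boundary into a block boundary. The same holds for $h^{-1}$. After composing with an element of $G$, we may therefore assume that $h(Z_P)=Z'_P$.

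By Lemmas \ref{le:branches}(3) and \ref{le:connected}, the components of $\partial X-Z_P$ are the sets $B_e-Z_e$ with $e$ beginning at $P$, and their frontiers are the pairs $Z_e$. Let $W$ be the closure of the union of these frontiers. Then $h(W)=W'$. The pairs in question are $\{(\ell^+,\alpha_\ell),(\ell^-,-\alpha_\ell)\}$, and by Fact \ref{fact:colors} the points $\ell^+$ for lines of any one color are dense in $\partial F$. Hence
\[
 W=\partial F\times\{\pm\alpha_1,\dots,\pm\alpha_r\}.
\]
By Lemma \ref{le:slopes}, $W$ meets every longitude in exactly $2\tw(X)+1$ points.

The poles are the points at which $Z_P$ is locally connected, and the longitudes are the components of their complement. So $h$ takes longitudes to longitudes, and $2\tw(X)+1=2\tw(X')+1$.
\end{proof}

\subsection{Matching Lines}
The geometric actions of $F$ on $Y$ and $Y'$ are arbitrary, and the functions $D$ and $D'$ need not be even approximately proportional. The next proposition repairs this by permuting the lines.

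\begin{prop}
\label{prop:lines}
There are a number $\lambda>0$, a homeomorphism $\psi$ of $\partial F$ and a color preserving permutation $\ell\mapsto\ell'$ of the lines such that $\psi(\ell^\pm)=(\ell')^\pm$, and $D'(\ell')/D(\ell)\to\lambda$ as $\ell$ leaves every finite set.
\end{prop}

\begin{proof}
We construct a sequence of partitions of $\partial F$ which is adapted to $Y$, but whose combinatorial pattern does not depend on $Y$.

\smallskip\noindent\textit{Cylinders and packets.}
For a nontrivial reduced word $\omega$, the \textit{cylinder} $[\omega]\subset\partial F$ is the set of infinite reduced words beginning with $\omega$. Its \textit{children} are the cylinders $[\omega x]$, where $x$ is a letter and $\omega x$ is reduced. A line is \textit{inside} a set if both of its endpoints lie in the set, and is \textit{split} by the set if exactly one does. A line $\ell$ is inside $[\omega]$ if and only if $\omega$ is a prefix of $g_\ell$. If $\omega$ ends with the letter $x$, then $[\omega]$ splits exactly one line, namely $\omega\langle x\rangle$. We call the endpoint $\omega x^\infty$ the \textit{center} of $[\omega]$.

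The \textit{packet} of a line $\ell$ of type $i$ is $[g_\ell a_i]\cup[g_\ell a_i^{-1}]$. Its two halves have centers $\ell^+$ and $\ell^-$, so a packet splits no line.

\smallskip\noindent\textit{Counting.}
Write $|g|=|go_Y|$ for $g\in F$. Since $Y$ is hyperbolic and the orbit map is a quasi-isometry, there is a constant $C\ge1$ such that $|a_i|\le C$ and
\begin{equation}
\label{eq:additive}
 |g|+|h|-C\le|gh|\le|g|+|h|\qquad\text{whenever the word $gh$ is reduced.}
\end{equation}
In particular a prefix $g$ of a word $h$ has $|g|\le|h|+C$, and $D(\ell)=|g_\ell|+O(1)$. By a theorem of Coornaert \cite[Th\'eor\`eme 7.2]{Co}, there is $\delta>0$ such that for $t\ge0$ the number of $g\in F$ with $|g|\le t$ lies between two positive multiples of $e^{\delta t}$.

Let $U\subset[\omega]$ be a set which contains a child of $[\omega]$, and fix a color. Let $\#(U,t)$ be the number of lines $\ell$ of this color inside $U$ with $|g_\ell|\le t$. After enlarging $C$, we have
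\begin{equation}
\label{eq:count}
 C^{-1}e^{\delta(t-|\omega|)}\le\#(U,t)\le Ce^{\delta(t-|\omega|)}\qquad\text{for }t\ge|\omega|+C.
\end{equation}
The upper bound follows from \eqref{eq:additive}. For the lower bound, suppose that $[\omega x]\subset U$. Given $g\in F$, choose a letter $y$ so that $\omega xyg$ is reduced, and extend this word as in Fact \ref{fact:colors}. This assigns to $g$ a line of the given color inside $U$ with $|g_\ell|\le|\omega|+|g|+O(1)$, and the assignment is boundedly many-to-one.

\smallskip\noindent\textit{Cells.}
Let $m=\lceil C^2e^{\delta C}\rceil$. For each $\omega$, choose $m$ lines of each color inside a single child of $[\omega]$, in such a way that all their packets are disjoint. Call these the \textit{spare packets} of $\omega$. By Fact \ref{fact:colors}, the chosen lines can be taken to satisfy $|g_\ell|\le|\omega|+b$ for a constant $b$.

A \textit{cell} of \textit{height} $|\omega|$ is a cylinder $[\omega]$ from which some, possibly none, of the spare packets of $\omega$ have been removed. A cell is open and closed and satisfies \eqref{eq:count}. It splits the same single line as $[\omega]$, and we give it the same center.

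\begin{claim}
For every sufficiently large integer $N$, every cell $U$ of height $|\omega|$ has a finite partition into cells with the following properties.
\begin{enumerate}
\item Exactly $N$ lines of each color inside $U$ are split by the new cells. The centers of the new cells are the endpoints of these lines together with the center of $U$.
\item The new cells have height $|\omega|+\delta^{-1}\log N+O(1)$, and the lines in {\rm(1)} satisfy
\[
 |\omega|-O(1)\le D(\ell)\le|\omega|+\delta^{-1}\log N+O(1).
\]
\end{enumerate}
The implied constants are independent of $U$ and $N$.
\end{claim}

Define $t$ by $Ce^{\delta(t-|\omega|)}=N$, where $N$ is so large that $t\ge|\omega|+b+2C$. Consider the words $h$ beginning with $\omega$ which are minimal subject to $|h|>t$. They satisfy $|h|\le t+C$, and their cylinders partition $[\omega]$. By the choice of $N$, each of these cylinders is contained in or disjoint from each spare packet of $\omega$. So those contained in $U$, which we call \textit{leaves}, partition $U$.

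A line $\ell$ inside $U$ is split by the leaves exactly when none of the words $h$ is a prefix of $g_\ell$. This implies $|g_\ell|\le t$, and it is implied by $|g_\ell|\le t-C$. By \eqref{eq:count}, the number of such lines of each color lies between $N/m$ and $N$. Their endpoints lie in distinct leaves, so there are at least $N/m$ leaves. The leaves therefore contain at least $N$ spare packets of each color.

Remove from the leaves just enough spare packets to bring the number of split lines of each color up to $N$. The new cells are what remains of the leaves, together with the two halves of each removed packet. Each new cell splits exactly one line, which gives (1). Their heights lie between $t-C$ and $t+b+2C$, and the lines in (1) satisfy $|\omega|-C\le|g_\ell|\le t+b+C$. This gives (2) and proves the claim.

\smallskip\noindent\textit{The matching.}
Choose $N_0$ large enough for the claim to hold for both $Y$ and $Y'$. The cells of level $1$ are the $2r$ cylinders $[a_i^{\pm1}]$. To pass from level $k$ to level $k+1$, apply the claim to each cell with $N=N_0+k$. Put
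\[
 L_k=\sum_{j=1}^{k-1}\log(N_0+j),
\]
so that $L_k/k\to\infty$. The cells of level $k$ have height $\delta^{-1}L_k+O(k)$. Their diameters therefore tend to $0$, and every line is eventually split. Finitely many lines are first split in passing from level $k$ to level $k+1$, and they satisfy
\[
 D(\ell)=\delta^{-1}L_k+O(k).
\]

Carry out the same construction for $Y'$, with its own exponent $\delta'$. Match the cells of level $1$, and the lines $\langle a_i\rangle$, by the identity. Given matched cells $U$ and $U'$, choose a color preserving bijection $\ell\mapsto\ell'$ between the lines in part (1) of the claim. Match the new cell centered at $\ell^\pm$ with the one centered at $(\ell')^\pm$, and match the two cells which inherit the old centers.

These matchings of nested partitions define a homeomorphism $\psi$ of $\partial F$. A center remains a center at all later levels, so $\psi(\ell^\pm)=(\ell')^\pm$. Matched lines are first split at the same level, so $D'(\ell')/D(\ell)\to\delta/\delta'$.
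\end{proof}

\subsection{Matching Blocks and Surfaces}
We need the known fact that lattices of equal covolume differ by a bounded displacement; see Duneau and Oguey \cite{DO}. We include the short proof.

\begin{lemma}
\label{le:lattice}
For every $M\in SL_r(\R)$ there is a bijection $\beta:\Z^r\to\Z^r$ such that $\beta(z)-Mz$ is bounded.
\end{lemma}

\begin{proof}
The matrices with this property are closed under multiplication, so it suffices to treat an elementary matrix, which adds $s$ times one coordinate to another. For $\beta$, add the integer part of that quantity instead.
\end{proof}

\begin{prop}
\label{prop:blocks}
Suppose that $X$ and $X'$ have the same twisted indices. Then there are a homeomorphism $\phi:Z_P\to Z'_P$, a type preserving permutation $\sigma$ of the edges at $P$, and increasing affine maps $\kappa_e:A_e\to A'_{\sigma e}$ such that:
\begin{enumerate}
\item $\phi(e^\pm)=(\sigma e)^\pm$, and the stretch factor of $\kappa_e$ depends only on the type of $e$.
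\item If points $p_k\in A_{e_k}$ converge to $\xi\in Z_P$, then $\kappa_{e_k}(p_k)\to\phi(\xi)$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $\lambda$, $\psi$ and $\ell\mapsto\ell'$ from Proposition \ref{prop:lines}. By Lemma \ref{le:slopes} there is an invertible diagonal matrix $M$ with $M\alpha_i=\lambda\alpha_i'$ for all $i$. The last diagonal entry is unconstrained, so we can arrange that $\det M=1$. Since $M$ commutes with $\rho$ and matched lines have the same color,
\[
 M\alpha_\ell=\lambda\alpha'_{\ell'}\qquad\text{for every line }\ell.
\]
Let $\beta$ be given by Lemma \ref{le:lattice}. For $u=u_\ell+z$ with $z\in\Z^r$, put $u'=u'_{\ell'}+\beta(z)$. Then $u'-Mu$ is bounded independently of $\ell$ and $u$. In the notation of \eqref{eq:axes}, define
\[
 \sigma(\ell,u)=(\ell',u'),\qquad
 \kappa\bigl(A_{\ell,u}(t)\bigr)=A'_{\ell',u'}(\lambda t),\qquad
 \phi(\eta,s)=\bigl(\psi(\eta),\lambda^{-1}Ms\bigr).
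\]
On the poles, let $\phi$ be the map induced by $M$. Then $\phi$ is a homeomorphism and (1) holds.

For (2), write $p_k=A_{\ell_k,u_k}(t_k)=(y_k,x_k)$, and write its image as $(y'_k,x'_k)$. We have
\[
 x'_k=u_k'+\lambda t_k\alpha'_{\ell_k'}=Mx_k+O(1).
\]
By \eqref{eq:depth} and Proposition \ref{prop:lines}, the ratio $(1+|y_k'|)/(1+|y_k|)$ is bounded away from $0$ and $\infty$, and it tends to $\lambda$ if $|y_k|\to\infty$. When $\xi$ is a pole, (2) now follows from Fact \ref{fact:slopes}.

When $\xi=(\eta,s)$, we get $x_k'/|y_k'|\to\lambda^{-1}Ms$, and it remains to show that $y'_k\to\psi(\eta)$. By passing to subsequences we may assume that the lines $\ell_k$ are all equal or all distinct. In the first case $t_k\to\pm\infty$ and $\eta=\ell_1^\pm$, and the conclusion is clear. In the second case $D(\ell_k)$ and $D'(\ell_k')$ tend to infinity. Since $Y$ and $Y'$ are hyperbolic, the closures of $\gamma_{\ell_k}$ in $\overline Y$ and of $\gamma'_{\ell_k'}$ in $\overline{Y'}$ have diameters tending to $0$. So $\ell_k^+\to\eta$, and $y'_k$ has the same limit as $\psi(\ell_k^+)$, namely $\psi(\eta)$.
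\end{proof}

The surfaces are flexible enough to absorb the reparametrizations $\kappa_e$.

\begin{prop}
\label{prop:surfaces}
Let $e$ and $e'$ be edges ending at surface vertices $w$ and $w'$, and let $\kappa:A_e\to A'_{e'}$ be an increasing affine map. Then there is an order preserving homeomorphism $\phi:Z_w\to Z'_{w'}$ such that, for every $\xi\in Z_w-Z_e$, the foot of $\phi(\xi)$ lies within $K_2$ of the image under $\kappa$ of the foot of $\xi$. The constant $K_2$ depends only on $X$, $X'$ and the stretch factor of $\kappa$.
\end{prop}

\begin{proof}
Use the notation $a,f_0,I,q$ of Section \ref{sec:surfaces} for $e$, and $a',I',q'$ for $e'$. Let $j(k)$ be the largest integer such that $(a')^{j(k)}q'\le\kappa(a^kq)$ in the order of $A'_{e'}$. The function $j$ is nondecreasing, takes each value finitely many times, and tends to $\pm\infty$ with $k$. The differences $j(k+1)-j(k)$ are bounded in terms of the stretch factor.

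Each translate of $I'$ contains infinitely many gaps. So we can choose a strictly increasing sequence $(f_k')_{k\in\Z}$ of edges at $w'$ with $Z'_{f_k'}\subset(a')^{j(k)}I'$. Send $a^kf_0$ to $f_k'$. Any two countable dense linear orders without endpoints are isomorphic, so this extends to an order isomorphism between the gaps of $Z_w$ and those of $Z'_{w'}$. That in turn induces an order preserving homeomorphism $\phi$ of the Cantor sets. It carries $a^kI$ into the union of the sets $(a')^jI'$ with $j(k)\le j\le j(k+1)$, as required.
\end{proof}

\subsection{The Boundary of $X$}

\begin{ThmC}
If $\tw(X)=\tw(X')$, then $\partial X$ and $\partial X'$ are homeomorphic.
\end{ThmC}

\begin{proof}
Every permutation of the indices $1,\dots,n-1$ induces an automorphism of $G$. Precomposing the action on $X'$ with one of these, we may assume that $X$ and $X'$ have the same twisted indices.

Working outward from the root, we construct a type preserving automorphism $\sigma$ of $T$ which fixes the root, and homeomorphisms $\phi_v:Z_v\to Z'_{\sigma v}$ such that
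\begin{equation}
\label{eq:agree}
 \phi_v(e^\pm)=(\sigma e)^\pm\qquad\text{for every edge $e$ at $v$.}
\end{equation}
At each block vertex we also obtain affine maps $\kappa_e$ as in Proposition \ref{prop:blocks}.
\begin{itemize}
\item At the root we use the maps of Proposition \ref{prop:blocks}.
\item At a surface vertex $w$ with incoming edge $e$, we apply Proposition \ref{prop:surfaces} to $\kappa_e$. This gives $\phi_w$, and its action on gaps defines $\sigma$ on the outgoing edges. Equation \eqref{eq:agree} holds because $\phi_w$ preserves order.
\item At a block vertex $v$ with incoming edge $f$ of type $i$, the edge $\sigma f$ is already defined and has type $i$. Let $e_i=\langle a_i\rangle$, and choose $g,g'\in G$ with $ge_i=f$ and $g'\sigma e_i=\sigma f$. At $v$ we use the maps chosen at the root, precomposed with $g^{-1}$ and postcomposed with $g'$. These still have the properties listed in Proposition \ref{prop:blocks}.
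\end{itemize}

If a point lies in both $Z_u$ and $Z_v$, then by Lemma \ref{le:branches}(1) it lies in $Z_e$ for every edge $e$ between $u$ and $v$. So by \eqref{eq:agree} the maps $\phi_v$ agree on overlaps, and so do their inverses. Together with the action of $\sigma$ on infinite paths, they define a bijection $h:\partial X\to\partial X'$ by Corollary \ref{co:structure}. It satisfies $h(B_e)=B'_{\sigma e}$ for every $e$.

Let $e$ end at a surface vertex and let $\xi\in B_e-Z_e$ have foot $p$. All points of a bead $B_f$ at that vertex have the same foot as $f^+$. So Proposition \ref{prop:surfaces} and Corollary \ref{co:feet}(1) show that
\begin{equation}
\label{eq:feet}
 \text{the ray from $o'$ to $h(\xi)$ passes within $K_1'+K_2$ of $\kappa_e(p)$.}
\end{equation}
The constant is uniform, because only finitely many stretch factors occur.

Since both boundaries are compact and metrizable, it remains to prove that $h$ is continuous. For this it suffices to show that whenever $\xi_k\to\xi$, some subsequence of $h(\xi_k)$ converges to $h(\xi)$. Begin with $v$ equal to the root. By Lemma \ref{le:branches}(3), after passing to a subsequence one of the following holds:
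\begin{enumerate}
\item[(a)] All $\xi_k$ lie in $Z_v$.
\item[(b)] $\xi_k\in B_{e_k}-Z_{e_k}$, where the $e_k$ are distinct edges beginning at $v$.
\item[(c)] All $\xi_k$ lie in $B_e-Z_e$ for a single edge $e$ beginning at $v$.
\end{enumerate}
In case (c), replace $v$ by the terminal vertex of $e$ and repeat. If this goes on forever we obtain an infinite path, and a diagonal subsequence eventually lies in each branch along it. Then $\xi$ is the irrational point of this path, and the images of the subsequence converge to $h(\xi)$ by Corollary \ref{co:feet}(2) applied to $X'$.

In case (a), we use the continuity of $\phi_v$.

In case (b), suppose first that $v$ is a surface vertex. The beads $B_{e_k}$ and $B'_{\sigma e_k}$ have diameters tending to $0$. So $e_k^+\to\xi$, and $h(\xi_k)$ has the same limit as $\phi_v(e_k^+)$, namely $h(\xi)$.

Suppose finally that $v$ is a block vertex, and let $p_k\in A_{e_k}$ be the foot of $\xi_k$. The edges $e_k$ are distinct, so the points $p_k$ leave every compact set. By Corollary \ref{co:feet}(1) and Fact \ref{fact:shadow}, $p_k\to\xi$. In particular $\xi\in Z_v$. By Proposition \ref{prop:blocks}(2), $\kappa_{e_k}(p_k)\to h(\xi)$. Now \eqref{eq:feet} and Fact \ref{fact:shadow} give $h(\xi_k)\to h(\xi)$.
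\end{proof}

\begin{Thm1}
For every positive integer $n$ there is a one-ended, torsion-free CAT(0) group with exactly $n$ boundaries.
\end{Thm1}

\begin{proof}
Take $G=G_{r,n}$ with $r\ge\max(n,2)$. By the proof of Theorem A, $G$ is the fundamental group of a compact nonpositively curved space, so it is a torsion-free CAT(0) group. It is one-ended because its boundaries are connected (Lemma \ref{le:connected}). By Theorems A, B and C, the twist number gives a bijection from the set of homeomorphism types of boundaries of $G$ to $\{0,1,\dots,n-1\}$.
\end{proof}

\begin{Thm2}
For every $r\ge2$ there are pairwise commensurable CAT(0) groups having exactly $1,2,\dots,r$ boundaries. In particular, rigidity is not a quasi-isometry invariant, and a rigid group can have a non-rigid subgroup of finite index.
\end{Thm2}

\begin{proof}
Take $G_{r,1},\dots,G_{r,r}$, and let $G_0$ be the common finite index subgroup of Proposition \ref{prop:commensurable}. The group $G_{r,1}$ is rigid. Its subgroup $G_0$ acts geometrically on every CAT(0) $G_{r,r}$--space, and so has at least $r$ boundaries.
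\end{proof}

\begin{thebibliography}{99}

\bibitem{BN} J. Behrstock and W.\,D. Neumann,
\emph{Quasi-isometric classification of graph manifold groups},
Duke Math. J. 141 (2008), 217--240.

\bibitem{BK} M. Ben-Zvi and R. Kropholler,
\emph{Right-angled Artin group boundaries},
arXiv:1910.07560.

\bibitem{BR} P.\,L. Bowers and K. Ruane,
\emph{Boundaries of nonpositively curved groups of the form $G\times\Z^n$},
Glasgow Math. J. 38 (1996), 177--189.

\bibitem{BH} M.\,R. Bridson and A. Haefliger,
\emph{Metric spaces of non-positive curvature},
Grundlehren der mathematischen Wissenschaften 319, Springer, 1999.

\bibitem{Co} M. Coornaert,
\emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov},
Pacific J. Math. 159 (1993), 241--270.

\bibitem{CK} C. Croke and B. Kleiner,
\emph{Spaces with nonpositive curvature and their ideal boundaries},
Topology 39 (2000), 549--556.

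\bibitem{DO} M. Duneau and C. Oguey,
\emph{Bounded interpolations between lattices},
J. Phys. A 24 (1991), 461--475.

\bibitem{GM} C. Guilbault and C. Mooney,
\emph{Cell-like equivalences and boundaries of CAT(0) groups},
arXiv:1011.1298.

\bibitem{HK} G.\,C. Hruska and B. Kleiner,
\emph{Hadamard spaces with isolated flats},
Geom. Topol. 9 (2005), 1501--1538.

\bibitem{HR} G.\,C. Hruska and K. Ruane,
\emph{Connectedness properties and splittings of groups with isolated flats},
arXiv:1705.00784.

\bibitem{JKRS} K. Jankiewicz, A. Karrer, K. Ruane and B. Sathaye,
\emph{The boundary rigidity of lattices in products of trees},
arXiv:2109.09175.

\bibitem{Mo1} C. Mooney,
\emph{Examples of non-rigid CAT(0) groups from the category of knot groups},
Algebr. Geom. Topol. 8 (2008), 1667--1690.

\bibitem{Mo2} C. Mooney,
\emph{Generalizing the Croke--Kleiner construction},
arXiv:0807.4745.

\bibitem{Ru} K. Ruane,
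\emph{Boundaries of CAT(0) groups of the form $\Gamma=G\times H$},
Topology Appl. 92 (1999), 131--152.

\bibitem{Wi} J.\,M. Wilson,
\emph{A CAT(0) group with uncountably many distinct boundaries},
J. Group Theory 8 (2005), 229--238.

\end{thebibliography}

\end{document}
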